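\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{On the Last--Simon Theorem in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Last and Simon, and independently Kotani, proved that the absolutely continuous spectrum of a one-dimensional almost periodic Schr\"odinger operator does not depend on the phase. We show that this fails in every dimension $d\ge 2$, on the lattice and in the continuum. It fails for the separable almost Mathieu operator at every supercritical coupling, for a dense set of frequencies. For limit-periodic potentials, pure point spectrum and purely absolutely continuous spectrum can occur in the same hull, and either can be the almost sure type. We obtain absolute continuity by comparison with periodic models followed by averaging.
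\end{abstract}

\maketitle

\section{Introduction}

This paper is about the extent to which the spectral type of an almost periodic Schr\"odinger operator depends on its phase. We shall show that in every dimension greater than one, a change of phase can turn the absolutely continuous spectrum from the empty set into the whole spectrum.

Let $\Omega$ be a compact metric space with a minimal action $\omega\mapsto\omega+n$ of $\Z^d$, and let $f$ be a continuous real function on $\Omega$. To each \emph{phase} $\omega\in\Omega$ is associated the operator
\begin{equation}\label{eq-family}
 (H_\omega u)(n)=\sum_{|n'-n|=1}u(n')+f(\omega+n)u(n)
\end{equation}
on $\ell^2(\Z^d)$. The potential is almost periodic when the action is by translations of a compact abelian group. Each $H_\omega$ is a strong limit of unitary conjugates of any other, so they all have the same spectrum. The question of whether the parts of the spectrum are also constant goes back to the early days of the subject \cite{Sim82}. For the point and singular continuous parts the answer is no \cite{JS94}. For the remaining part there is the following result.

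\begin{theorem}[Last--Simon \cite{LS99}, Kotani \cite{Kot97}]\label{thm-ls}
If $d=1$, then the absolutely continuous spectrum of $H_\omega$ is independent of $\omega$. The same is true on the hull of an almost periodic potential on $\R$.
\end{theorem}

The proofs use transfer matrices and Weyl functions. When $d\ge2$, the absolutely continuous spectrum is still almost surely constant with respect to any ergodic measure. But as far as we know it has remained open whether there can be exceptional phases.

Our main example is the separable almost Mathieu operator on $\Z^d$, whose potential is
\begin{equation}\label{eq-amo}
 2\lambda\sum_{j=1}^d\cos 2\pi(\theta_j+n_j\alpha_j),\qquad \theta\in(\R/\Z)^d .
\end{equation}
This is a minimal family whenever all the frequencies $\alpha_j$ are irrational.

\begin{theorem}\label{thm-amo}
Let $d\ge2$ and $\lambda>1$. For a dense set of vectors $(\alpha_1,\dots,\alpha_d)$ with irrational coordinates, the operator with potential \eqref{eq-amo} has purely singular continuous spectrum for almost every $\theta$, and purely absolutely continuous spectrum for a dense set of $\theta$.
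\end{theorem}

With limit-periodic potentials the contrast can be made sharper, it can be reversed, and the potential can be small. Let $X$ be the group of $2$-adic integers, equipped with Haar measure.

\begin{theorem}\label{thm-lp}
Let $d\ge2$ and $\Omega=X^d$. Each of the following holds for the family \eqref{eq-family}, for some continuous $f$ of arbitrarily small norm.
\begin{enumerate}[\rm(i)]
\item The spectrum is pure point for almost every phase, and purely absolutely continuous for every phase in $\Z^d$.
\item The spectrum is purely absolutely continuous for almost every phase, and pure point for every phase in $\Z^d$.
\end{enumerate}
In both cases the spectrum is purely singular continuous for a dense $G_\delta$ set of phases.
\end{theorem}

\begin{theorem}\label{thm-cont}
Let $d\ge2$. There are a continuous limit-periodic function $V$ on $\R^d$, of arbitrarily small norm, and a uniform limit $\widetilde V$ of its translates, such that $-\Delta+V$ has purely absolutely continuous spectrum and $-\Delta+\widetilde V$ has purely singular spectrum.
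\end{theorem}

To describe the method, take $d=2$. Our potentials are separable, so their spectral measures are convolutions $\mu*\nu$. The factors are weak limits of spectral measures $\mu_k$ and $\nu_k$ of periodic operators. The approximants are absolutely continuous, but weak convergence does not pass this property on to the limit.

Higson and Tan \cite{HT} overcame a similar obstacle in their proof of Weyl's spectral theorem. They compare an operator with a translation-invariant model through a weak relation that they call \emph{asymptotic containment}, which by itself gives only an inclusion of spectra. They promote it to absolute continuity of spectral measures by matching the eigenfunctions of the operator with those of the model, and then averaging over a one-parameter group.

Our argument has a similar outline. Our models are periodic, the matching is Lemma~\ref{lem-match}, and the group is that of translations of the energy axis. The average is supplied by the second coordinate, since
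\[
 (\mu_k-\mu_{k-1})*\nu_k=\int(\mu_k-\mu_{k-1})(\,\cdot-s)\,d\nu_k(s).
\]
If $\nu_k$ is smooth at some scale $\eta$, and if $\mu_k$ and $\mu_{k-1}$ look alike at that scale, then this average is small in total variation. The two coordinates take turns in averaging one another, and the limit is absolutely continuous.

The phase enters through the scale $\eta$. At frequency $p/q$ and a typical phase, the bands of the almost Mathieu operator have total length about $\lambda^{-q}$. But if the potential has centers of symmetry at distance roughly $q/4$ on either side of the origin, then the spectral measure is already smooth at the much larger scale $\lambda^{-4q/5}$. We change the other frequency by $\lambda^{-9q/10}$. The averaging conceals this change at the symmetric phases, and fails to conceal it at the typical ones.

Several ingredients have earlier sources. Singular one-dimensional operators can add up to an absolutely continuous one, as Simon \cite{Sim96} showed following an idea of Malozemov and Molchanov; see also \cite{DGS15} for densities of states. Reflection symmetry was used by Jitomirskaya and Simon \cite{JS94} to exclude eigenvalues at special phases. The semicontinuity arguments are of the kind introduced in \cite{Sim95}. Limit-periodic operators with pure point spectrum were constructed by P\"oschel \cite{Pos83}, and by Damanik and Gorodetski \cite{DG16}, from whom we take the idea of adding random perturbations with longer and longer periods. A different one-dimensional theorem on absolutely continuous spectrum, concerning decaying potentials, was recently shown by Becker and Yang \cite{BY26} to fail in higher dimensions.

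The first two frequencies in Theorem~\ref{thm-amo} are Liouville numbers. We do not know whether the conclusion can hold when all the frequencies are Diophantine.

Section~\ref{sec-models} sets out the general method. The three theorems are proved in Sections~\ref{sec-amo}, \ref{sec-lp} and~\ref{sec-cont}, which are independent of one another. An appendix reviews a localization estimate that is needed in Section~\ref{sec-lp}.

\section{Periodic Models and Averaging}\label{sec-models}

For a bounded real sequence $V$, let $H_V$ be the Schr\"odinger operator on $\ell^2(\Z)$ with potential $V$, and let $\mu_V$ be the spectral measure of $\delta_0$. If $V_j\to V$ pointwise and boundedly, then $\mu_{V_j}\to\mu_V$ weakly, because the moments converge. For a separable potential $V_1(n_1)+\dots+V_d(n_d)$, the spectral measure of $\delta_n$ is the convolution of the measures $\mu_{V_j(\cdot+n_j)}$. These convolutions therefore determine the spectral type.

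We write $\|\cdot\|$ for the total variation norm of a measure, $|\cdot|$ for Lebesgue measure, and $P_\eta(x)=\eta/\pi(x^2+\eta^2)$ for the Poisson kernel. Positive constants $C$ and $c$ may change from line to line. We shall use Scheff\'e's lemma in the following form: if $\rho_j$ and $\rho$ are probability densities, and $\rho_j\to\rho$ almost everywhere on $\{\rho>0\}$, then $\|\rho_j-\rho\|=2\int(\rho-\rho_j)_+\to0$. In particular $\mu\mapsto P_\eta*\mu$ is continuous from the weak topology on probability measures to the norm topology.

\begin{lemma}\label{lem-average}
If $\mu$, $\mu'$ and $\nu$ are probability measures on $\R$, and $\eta>0$, then
\begin{align}
 \|(\mu'-\mu)*\nu\|&\le 2\|\nu-P_\eta*\nu\|+\|P_\eta*(\mu'-\mu)\|,\label{eq-av1}\\
 \|(\mu'-\mu)*\nu\|&\le \|\nu-P_\eta*\nu\|+\|P_\eta*\mu'-\mu\|.\label{eq-av2}
\end{align}
If $\nu$ is absolutely continuous and $\mu_j\to\mu$ weakly, then $\mu_j*\nu\to\mu*\nu$ in norm.
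\end{lemma}

\begin{proof}
The measure $(\mu'-\mu)*\nu$ is equal to both of
\begin{gather*}
 (\mu'-\mu)*(\nu-P_\eta*\nu)+P_\eta*(\mu'-\mu)*\nu,\\
 \mu'*(\nu-P_\eta*\nu)+(P_\eta*\mu'-\mu)*\nu .
\end{gather*}
This gives the inequalities. The last assertion follows from \eqref{eq-av1} on letting first $j\to\infty$ and then $\eta\to0$.
\end{proof}

The absolutely continuous measures form a norm-closed subspace. So a weak limit of absolutely continuous measures is absolutely continuous, provided that the successive differences are summable in norm. All our proofs of absolute continuity will end this way.

To apply the lemma we need to estimate $\|\nu-P_\eta*\nu\|$ for the models. Let $T(n)\in SL(2,\R)$ be the matrix that takes $(u(0),u(-1))$ to $(u(n),u(n-1))$ for every solution of $H_Vu=Eu$. Suppose that $V$ has period $q$. Let $D(E)$ be the trace of $T(q)$, and let $b(E)$ be its upper right entry. These are polynomials of degrees $q$ and $q-1$. We recall the following from Floquet theory \cite[Chapter 7]{Tes00}. The spectrum is the set $\{|D|\le2\}$, which is a union of at most $q$ intervals. The measure $\mu_V$ is absolutely continuous, with density
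\begin{equation}\label{eq-density}
 \rho=\frac{|b|}{\pi\sqrt{4-D^2}}\qquad\text{on }\{|D|<2\}.
\end{equation}
Finally, $\mu_V$ is the average over $\kappa\in[0,2\pi]$ of probability measures carried by the sets $\{D=2\cos\kappa\}$.

\begin{lemma}\label{lem-smooth}
If $V$ has period $q$, and if $|b|\le B$ on the spectrum, then
\[
 \|\mu_V-P_\eta*\mu_V\|\le C(qB\eta)^{1/2},
\]
with $C$ an absolute constant. In particular the left side tends to $0$ with $\eta$, uniformly over any bounded set of $q$-periodic potentials.
\end{lemma}

\begin{proof}
For $t>0$, the boundary points of $\{\rho>t\}$ are roots of $4-D^2$ or of $b^2-\pi^2t^2(4-D^2)$. Both polynomials have degree $2q$, so the set has at most $4q$ components. Integrating its indicator function over $0<t<M$, we find that translation by $s$ changes $\min(\rho,M)$ by at most $8qM|s|$ in norm.

Where $\rho>M$ we have $\sqrt{4-D^2}<B/M$. By the last of the facts recalled above, this set has $\mu_V$-measure at most $B/M$. Hence
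\[
 \|\rho(\cdot-s)-\rho\|\le 8qM|s|+2B/M .
\]
The minimum over $M$ is $8(qB|s|)^{1/2}$. Now integrate against $P_\eta(s)\,ds$.
\end{proof}

In general the only bound on $b$ is the norm of a transfer matrix over a full period. Symmetry allows a shorter interval to be used.

\begin{lemma}\label{lem-reflect}
If $V$ has period $q$, and if $V(m-n)=V(n)$ for some integer $m$ and all $n$, then on the spectrum
\[
 |b|\le\|T(m+1)\|+\|T(m+1-q)\| .
\]
\end{lemma}

\begin{proof}
The maps $u\mapsto u(m-q-\cdot)$ and $u\mapsto u(m-\cdot)$ are involutions of the space of solutions. In the coordinates $(u(0),u(-1))$, their matrices $J_1$ and $J_2$ are $T(m+1-q)$ and $T(m+1)$ with the rows interchanged. They have determinant $-1$, and hence trace $0$:
\[
 J_i=\begin{pmatrix}a_i&b_i\\c_i&-a_i\end{pmatrix},\qquad a_i^2+b_ic_i=1 .
\]
The composition of the involutions is translation by $q$, so $T(q)=J_1J_2$. Thus $b=a_1b_2-a_2b_1$ and $D=2a_1a_2+b_1c_2+b_2c_1$. Squaring the first formula and substituting $a_i^2=1-b_ic_i$ gives
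\[
 b^2=b_1^2+b_2^2-Db_1b_2 .
\]
If $|D|\le2$, then $|b|\le|b_1|+|b_2|$.
\end{proof}

To detect singular spectrum we shall use two functionals of a probability measure:
\[
 S(\mu)=\inf_{U\text{ open}}\bigl(\mu(\R\setminus U)+|U|\bigr),\qquad
 \Psi_a(\mu)=\int\min\bigl(1,\mu(\{E\})/a\bigr)\,d\mu(E)\quad(a>0).
\]
Both take values in $[0,1]$. The first is at most $|\operatorname{supp}\mu|$, and it vanishes precisely when $\mu$ is singular. The second vanishes precisely when $\mu$ has no atoms, and as $a\to0$ it increases to the total mass of the atoms.

Both functionals are upper semicontinuous in the weak topology. For $S$ this holds because the measure of a closed set is upper semicontinuous. As for $\Psi_a$, it is the infimum over $\delta>0$ of the continuous functionals obtained by replacing $\mu(\{E\})$ with $\int(1-|E-E'|/\delta)_+\,d\mu(E')$.

\section{Almost Mathieu Operators}\label{sec-amo}

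In this section we shall prove Theorem~\ref{thm-amo}. Fix $\lambda>1$, on which constants may depend, and put $v(\theta)=2\lambda\cos2\pi\theta$. Write $H_{\alpha,\theta}$ and $\mu_{\alpha,\theta}$ for the one-dimensional operator and measure associated to $V(n)=v(\theta+n\alpha)$. We shall use these known results:
\begin{enumerate}[\rm(a)]
\item If $\alpha=p/q$ in lowest terms, then $D(E,\theta)+2\lambda^q\cos2\pi q\theta$ is independent of $\theta$. This is Chambers' formula; see \cite{AvMS90}.
\item The set $\Sigma_\alpha=\bigcup_\theta\Spec(H_{\alpha,\theta})$ is compact, and is continuous in $\alpha$ for the Hausdorff metric \cite{AvMS90}.
\item If $\alpha$ is irrational and $E\in\Sigma_\alpha$, then $\limsup_{n\to\infty} n^{-1}\max_\theta\log\|T(n)\|\le\log\lambda$. Indeed the Lyapunov exponent is $\log\lambda$ \cite{BJ02}, and it is a uniform upper bound by unique ergodicity \cite{Fur97}.
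\end{enumerate}

The first two lemmas describe the typical phases and the symmetric ones.

\begin{lemma}\label{lem-typical}
If $\alpha=p/q$ in lowest terms, then $|\Spec(H_{\alpha,\theta})|\le q^2\lambda^{-q}$ for all $\theta\in[0,1]$ outside a set of measure $C/q$.
\end{lemma}

\begin{proof}
Let $Y$ be the set of $\theta\in[0,1]$ with $|\sin2\pi q\theta|\ge1/q$. Its complement has measure at most $1/q$. By (a), the condition that a given $E$ belongs to the spectrum confines $\cos2\pi q\theta$ to an interval of length $2\lambda^{-q}$. So it confines $\theta\in Y$ to a set of measure at most $q\lambda^{-q}$. The spectra lie in a fixed bounded interval, and therefore
\[
 \int_Y|\Spec(H_{\alpha,\theta})|\,d\theta\le Cq\lambda^{-q}.
\]
Apply Markov's inequality.
\end{proof}

\begin{lemma}\label{lem-special}
Let $\mathcal N\subseteq\R^2$ be nonempty and open, and let $k\ge1$. There is a constant $C$, and there are points $(\beta,\phi)\in\mathcal N$ with $\beta=p/q$ in lowest terms and $q$ arbitrarily large, such that
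\[
 \|\mu_{\beta,\phi+y\beta}-P_\eta*\mu_{\beta,\phi+y\beta}\|\le C\bigl(q\lambda^{3q/4}\eta\bigr)^{1/2}
\]
for all $\eta>0$ and all integers $y$ with $|y|\le k$.
\end{lemma}

\begin{proof}
Choose $(\beta',\phi')\in\mathcal N$ with $\beta'$ irrational. By (c), for each $E\in\Sigma_{\beta'}$ there is $n_E\ge1$ such that $\|T(n_E)\|<\lambda^{9n_E/8}$ for all phases. This inequality persists for frequencies and energies near $(\beta',E)$. By submultiplicativity, compactness and (b), there is a constant $C$ such that
\begin{equation}\label{eq-growth}
 \|T(n)\|\le C\lambda^{9|n|/8}
\end{equation}
for all $\beta$ near $\beta'$, all $E\in\Sigma_\beta$, all phases and all $n\in\Z$. For negative $n$ we use the fact that a matrix in $SL(2,\R)$ has the same norm as its inverse.

Given $\delta>0$, some finite set of consecutive multiples of $\beta'/2$ is $\delta$-dense modulo $1$. It follows that if $\beta=p/q$ is close enough to $\beta'$, so that in particular $q$ is large, then the multiples $-m\beta/2$ with $2q/5\le m\le3q/5$ are $2\delta$-dense. We may therefore choose such an $m$, and $\phi\equiv-m\beta/2\pmod 1$, with $(\beta,\phi)\in\mathcal N$.

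The potential $v(\phi+y\beta+n\beta)$ is invariant under $n\mapsto m-2y-n$. If $q$ is large and $|y|\le k$, then $|m-2y+1|$ and $|m-2y+1-q|$ are at most $2q/3$. By Lemma~\ref{lem-reflect} and \eqref{eq-growth}, we may take $B=C\lambda^{3q/4}$ in Lemma~\ref{lem-smooth}.
\end{proof}

Next we compare an operator with a nearby periodic model. If the frequency changes by $h$, then the resolvent identity gives agreement of the spectral measures at scales larger than $h^{1/2}$. This is not enough for our purpose. We get closer to the scale $h$ by matching the decaying solutions with those of the model, one period at a time. The use of hyperbolic geometry for such comparisons is familiar; see \cite{FHS06}.

\begin{lemma}\label{lem-match}
If $\alpha_0$ is rational, then
\[
 \lim_{\eta\to0}\ \sup\bigl\{\,\|P_\eta*\mu_{\alpha,\theta}-\mu_{\alpha_0,\theta}\| : \theta\in\R,\ |\alpha-\alpha_0|\le\eta^{9/8}\,\bigr\}=0 .
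\]
\end{lemma}

\begin{proof}
By compactness it suffices to consider a sequence of triples $(\eta,\alpha,\theta)$ along which $\eta\to0$, $\theta\to\theta_0$ and $|\alpha-\alpha_0|\le\eta^{9/8}$. We omit the index. Fix $E$ with $|D(E,\theta_0)|<2$, where $D$ is the discriminant at frequency $\alpha_0$. By \eqref{eq-density}, the density of $\mu_{\alpha_0,\theta}$ at $E$ converges to that of $\mu_{\alpha_0,\theta_0}$. By Scheff\'e's lemma, we need only show that $(P_\eta*\mu_{\alpha,\theta})(E)$ has the same limit. Constants below may depend on $E$, $\alpha_0$ and $\theta_0$.

Put $z=E+i\eta$. Let $g(\alpha,\theta,z)=\langle\delta_1,(H^+-z)^{-1}\delta_1\rangle$, where $H^+$ is the restriction of $H_{\alpha,\theta}$ to the positive integers. Since $v$ is even,
\begin{equation}\label{eq-green}
 \pi(P_\eta*\mu_{\alpha,\theta})(E)=\im\frac1{v(\theta)-z-g(\alpha,\theta,z)-g(\alpha,-\theta,z)} .
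\end{equation}
Let $r$ be the denominator of $\alpha_0$, and define
\[
 \Phi_{\alpha,\theta,z}=\varphi_1\circ\dots\circ\varphi_r,\qquad \varphi_n(w)=\frac1{v(\theta+n\alpha)-z-w}.
\]
Then $g(\alpha,\theta,z)=\Phi_{\alpha,\theta,z}\bigl(g(\alpha,\theta+r\alpha,z)\bigr)$.

The M\"obius map $\Phi_{\alpha_0,\theta_0,E}$ is represented by a matrix in $SL(2,\R)$ with trace $\pm D(E,\theta_0)$. So it has a fixed point in the upper half-plane, at which its derivative is not $1$. By the implicit function theorem, this extends to a fixed point $w(\alpha,\theta,z)$ that depends smoothly on parameters near $(\alpha_0,\theta_0,E)$.

Let $L=\lfloor\eta^{-17/16}\rfloor$. For $0\le l\le L$ put
\[
 \theta^{l}=\theta+lr(\alpha-\alpha_0),\qquad g_l=g(\alpha,\theta^{l},z),\qquad w_l=w(\alpha,\theta^{l},z).
\]
The $\theta^l$ tend to $\theta_0$ uniformly. So eventually the $w_l$ are defined, lie in a fixed compact subset of the upper half-plane, and satisfy $|w_l-w_{l+1}|\le C\eta^{9/8}$. The map $\Phi_{\alpha,\theta^l,z}$ fixes $w_l$, and it takes $g_{l+1}$ to $g_l$ because $r\alpha_0$ is an integer.

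Consider
\[
 \gamma(w,w')=\frac{|w-w'|}{(\im w\,\im w')^{1/2}}=2\sinh\tfrac12\operatorname{dist}(w,w'),
\]
where the distance is hyperbolic. Each $\varphi_n$ is translation by $i\eta$ followed by an isometry, so it does not increase $\gamma$. The first translation multiplies $\gamma(g_{l+1},w_l)$ by at most $(\im w_l/(\im w_l+\eta))^{1/2}\le1-c\eta$. Using the triangle inequality, and the bound $\sinh(x+y)\le e^y\sinh x+\sinh y$ for $x,y\ge0$, we find that for small $\eta$,
\[
 \gamma(g_l,w_l)\le(1-c\eta)\,\gamma(g_{l+1},w_l)\le(1-c\eta/2)\,\gamma(g_{l+1},w_{l+1})+C\eta^{9/8}.
\]
Since $|g_L|\le1/\eta$ and $\im g_L\ge c\eta$, we have $\gamma(g_L,w_L)\le C\eta^{-3/2}$. Therefore
\[
 \gamma(g_0,w_0)\le C\eta^{-3/2}e^{-c\eta L/2}+C\eta^{1/8}\longrightarrow0 .
\]

Thus $g(\alpha,\theta,z)$ converges to $w(\alpha_0,\theta_0,E)$. The same argument applies to $-\theta$, since $D$ is even in $\theta$. So \eqref{eq-green} has a limit that does not depend on the sequence. Taking $\alpha=\alpha_0$ and $\theta=\theta_0$ throughout identifies the limit as $\pi$ times the density of $\mu_{\alpha_0,\theta_0}$ at $E$.
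\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-amo}]
Suppose first that $d=2$. Write $(\alpha,\beta)$ for the frequencies and $(\theta,\phi)$ for the phases. By Fatou's lemma the function
\[
 F(\alpha,\beta)=\int_0^1\!\!\int_0^1(S+\Psi_1)(\mu_{\alpha,\theta}*\mu_{\beta,\phi})\,d\theta\,d\phi
\]
is upper semicontinuous.

Let $Q_0\subseteq\R^3$ be any closed ball with positive radius and rational center $(\alpha_0,\beta_0,\phi_0)$. We shall construct nested closed balls $Q_k$, with positive radii tending to $0$ and with centers $(\alpha_k,\beta_k,\phi_k)$, where $\alpha_k$ and $\beta_k$ are rational. With the notation $\nu_{k,y}=\mu_{\beta_k,\phi_k+y\beta_k}$, we require for $k\ge1$ that:
\begin{enumerate}[\rm(i)]
\item At each point $(\alpha,\beta,\phi)$ of $Q_k$ we have $F(\alpha,\beta)<1/k$, and neither $\alpha$ nor $\beta$ is a fraction with denominator at most $k$.
\item For all $\theta$ and all $|y|\le k$,
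\[
 \|\mu_{\alpha_k,\theta}*\nu_{k,y}-\mu_{\alpha_{k-1},\theta}*\nu_{k-1,y}\|\le2^{-k}.
\]
\end{enumerate}

Suppose that $Q_{k-1}$ is given. The measures $\mu_{\alpha_{k-1},\theta}$ come from a bounded set of potentials with a common period. By Lemma~\ref{lem-smooth} and \eqref{eq-av1}, the point $(\beta_{k-1},\phi_{k-1})$ has an open neighborhood $\mathcal N$ on which
\begin{equation}\label{eq-step1}
 \|\mu_{\alpha_{k-1},\theta}*(\mu_{\beta,\phi+y\beta}-\nu_{k-1,y})\|\le2^{-k-1}
\end{equation}
for all $\theta$ and all $|y|\le k$. Shrink $\mathcal N$ so that $\{\alpha_{k-1}\}\times\overline{\mathcal N}$ lies in the interior of $Q_{k-1}$. Choose $(\beta_k,\phi_k)\in\mathcal N$ as in Lemma~\ref{lem-special}, with denominator $q$, and set
\[
 N=\lceil\lambda^{9q/10}\rceil,\qquad \alpha_k=\alpha_{k-1}+1/N,\qquad \eta=\lambda^{-4q/5}.
\]
We claim that this choice works if $q$ is large enough.

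We have $1/N\le\eta^{9/8}$. So \eqref{eq-av2} and Lemmas~\ref{lem-special} and~\ref{lem-match} give
\[
 \|(\mu_{\alpha_k,\theta}-\mu_{\alpha_{k-1},\theta})*\nu_{k,y}\|\le C(q\lambda^{-q/20})^{1/2}+o(1)\qquad(q\to\infty),
\]
uniformly in $\theta$ and $|y|\le k$. Together with \eqref{eq-step1}, this proves (ii) for large $q$.

Let $r_0$ and $r$ be the denominators of $\alpha_{k-1}$ and $\alpha_k$. Then $N/r_0\le r\le Nr_0$. The spectra of $H_{\alpha_k,\theta}$ and $H_{\beta_k,\phi}$ are unions of at most $r$ and $q$ intervals, respectively. By Lemma~\ref{lem-typical}, for $(\theta,\phi)$ outside a set of measure $C/r+C/q$, the sum of these spectra has measure at most
\[
 q\cdot r^2\lambda^{-r}+r\cdot q^2\lambda^{-q}.
\]
This tends to $0$ as $q\to\infty$. The sum of the spectra supports $\mu_{\alpha_k,\theta}*\mu_{\beta_k,\phi}$, and this measure has no atoms. Hence $F(\alpha_k,\beta_k)\to0$. For large $q$, then, the point $(\alpha_k,\beta_k,\phi_k)$ is interior to $Q_{k-1}$ and satisfies the conditions in (i). Those conditions are open, so a small ball $Q_k$ about this point completes the step.

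Let $(\alpha,\beta,\phi_*)$ be the common point of the balls. By (i), $\alpha$ and $\beta$ are irrational and $F(\alpha,\beta)=0$. So $\mu_{\alpha,\theta}*\mu_{\beta,\phi}$ is singular continuous for almost every $(\theta,\phi)$. Lebesgue measure is translation-invariant, so almost surely the same is true of the spectral measure of every $\delta_n$.

By (ii), on the other hand, $\mu_{\alpha,\theta}*\mu_{\beta,\phi_*+y\beta}$ is absolutely continuous for every $\theta$ and every $y\in\Z$. The operator therefore has purely absolutely continuous spectrum at all the phases $(\theta,\phi_*+y\beta)$, and these are dense. Since $Q_0$ was arbitrary, the theorem is proved for $d=2$.

If $d>2$, let the remaining frequencies be any Diophantine numbers. The corresponding one-dimensional operators have pure point spectrum for almost every phase \cite{Jit99}. Convolution with a pure point measure preserves singular continuity, and convolution with any probability measure preserves absolute continuity. The theorem follows.
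\end{proof}

\section{Limit-Periodic Potentials}\label{sec-lp}

For $f\in C(X)$ and $\omega\in X$, let $H_{f,\omega}$ and $\mu_{f,\omega}$ be the one-dimensional operator and measure associated to $V(n)=f(\omega+n)$. The two halves of Theorem~\ref{thm-lp} are special cases of one statement.

\begin{theorem}\label{thm-sets}
Let $X_{ac}$ and $X_{pp}$ be disjoint, $\sigma$-compact, $\Z$-invariant subsets of $X$, and let $\tau$ be a probability measure on $X_{pp}$. There are $f,g\in C(X)$, of arbitrarily small norm, such that:
\begin{enumerate}[\rm(i)]
\item $\mu_{f,\omega}*\mu_{g,\omega'}$ is absolutely continuous for all $\omega,\omega'\in X_{ac}$.
\item $H_{f,\omega}$ and $H_{g,\omega}$ have pure point spectrum for $\tau$-almost every $\omega$.
\end{enumerate}
\end{theorem}

To deduce Theorem~\ref{thm-lp}, use the function $f(\omega_1)+g(\omega_2)+\dots+g(\omega_d)$. Let one of the two sets be $\Z$, and let the other be an invariant $\sigma$-compact subset of $X\setminus\Z$ of full measure. Let $\tau$ be Haar measure or the point mass at $0$, as appropriate. For the last assertion of Theorem~\ref{thm-lp}, the phases with purely singular spectrum and those with no eigenvalues form $G_\delta$ sets, by the semicontinuity of $S$ and $\Psi_1$. Each set contains an orbit and so is dense.

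We shall construct $f$ at random. Write $X_{ac}$ and $X_{pp}$ as increasing unions of compact sets $K_k$ and $L_k$. Start with $f_0=0$ and a large power $p_0$ of $2$. Given $p_{k-1}$, put $\varepsilon_k=p_{k-1}^{-12}$, and choose any integer $R_k\ge\varepsilon_k^{-3}$. The translates of $K_k$ and of $L_k$ by the integers in $[-R_k,R_k]$ form two disjoint compact sets. Choose a power $p_k\ge R_k^4$ of $2$ so large that these sets are disjoint modulo $p_k$.

Define $\sigma_k\colon\Z/p_k\Z\to\R$ to be $\varepsilon_k$ on the image of the second set, and $1/R_k$ elsewhere. Let $\xi_k(j)$, for $k\ge1$ and $j\in\Z/p_k\Z$, be independent random variables, uniform on $[0,1]$. Regarding $\sigma_k$ and $\xi_k$ as functions on $X$, set
\[
 f_k=f_{k-1}+\sigma_k\xi_k,\qquad f=\lim_{k\to\infty} f_k .
\]
Then $0\le f\le\sum\varepsilon_k$, which is as small as we please, and which we take to be less than $1$.

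\begin{proposition}\label{prop-pp}
However the $R_k$ and $p_k$ are chosen, for each $\omega\in X_{pp}$ the measure $\mu_{f,\omega}$ is almost surely pure point.
\end{proposition}

Granting this for the moment, we can finish the argument.

\begin{proof}[Proof of Theorem~\ref{thm-sets}]
Construct $g$ in the same way, with parameters $R'_k$ and $p'_k$. We choose the parameters, which are not random, in the order $R_1,p_1,R_1',p_1',R_2,\dots$.

When $R_k$ is to be chosen, the period of $g_{k-1}$ is known. By Lemma~\ref{lem-smooth} there is $\eta>0$ such that $\|\nu-P_\eta*\nu\|\le2^{-k}$ for every $\nu=\mu_{g_{k-1},\omega'}$ that can occur. If $\omega\in K_k$, then the potentials $f_k(\omega+n)$ and $f_{k-1}(\omega+n)$ differ by at most $1/R_k$ for $|n|\le R_k$. The map $V\mapsto P_\eta*\mu_V$ is uniformly continuous on the compact space $[0,1]^\Z$. So if $R_k$ is large enough, \eqref{eq-av1} gives
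\[
 \|(\mu_{f_k,\omega}-\mu_{f_{k-1},\omega})*\mu_{g_{k-1},\omega'}\|\le3\cdot2^{-k}\qquad(\omega\in K_k,\ \omega'\in X)
\]
for all values of the random variables. In the same way, choose $R_k'$ so that
\[
 \|\mu_{f_k,\omega}*(\mu_{g_k,\omega'}-\mu_{g_{k-1},\omega'})\|\le3\cdot2^{-k}\qquad(\omega\in X,\ \omega'\in K_k).
\]
Then (i) holds for every realization. By Proposition~\ref{prop-pp}, the invariance of $X_{pp}$, and Fubini's theorem, (ii) holds for almost every realization.
\end{proof}

We shall prove Proposition~\ref{prop-pp} by following the sizes of the atoms through a sequence of finite intervals. The tool is rank one spectral averaging, as in \cite{SW86}.

Let $V$ be a potential on a finite interval of integers that has $0$ in its interior. Let $H_\pm$ be the restrictions of the operator to the positive and negative parts of the interval, and put
\[
 u_\pm(E)=(H_\pm-E)^{-1}\delta_{\pm1},\qquad \Theta(E)=E-V(0)+u_+(1)+u_-(-1).
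\]
Then $\Theta'=1+\|u_+\|^2+\|u_-\|^2$. Let $\mu^v$ be the spectral measure of $\delta_0$ for the potential $V+v\delta_0$ on the interval. Tildes will indicate the same objects for a second interval and potential. Let $J=[-3,3]$.

\begin{lemma}\label{lem-rank-one}
Let $0<s\le1$, and suppose that $V+v\delta_0$ and $\widetilde V+v\delta_0$ take values in $[0,1]$ for $0\le v\le s$. If $|\Theta-\widetilde\Theta|\le\kappa$ and $|\Theta'-\widetilde\Theta'|\le\kappa$ on $J\setminus Z$, then for every $a>0$,
\[
 \Bigl|\frac1s\int_0^s\bigl(\Psi_a(\mu^v)-\Psi_a(\widetilde\mu^v)\bigr)\,dv\Bigr|\le\frac{|Z|+5\kappa}{s}.
\]
\end{lemma}

\begin{proof}
The Borel transform of $\mu^v$ is $1/(v-\Theta)$. So the atoms of $\mu^v$ are the solutions of $\Theta(E)=v$, and their masses are $1/\Theta'(E)$. A change of variables shows that $|\Theta^{-1}(I)|=|I|$ for every interval $I$, and that
\[
 \int_0^s\Psi_a(\mu^v)\,dv=\int_J1_{[0,s]}(\Theta(E))\min\bigl(1,1/(a\Theta'(E))\bigr)\,dE .
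\]
Compare this with the same formula for $\widetilde\Theta$. The set $Z$ contributes at most $|Z|$ to the difference. Outside $Z$, the indicator functions can differ only where $\Theta$ is within $\kappa$ of $0$ or $s$, and this set has measure at most $4\kappa$. Where both indicator functions are $1$, the integrands differ by at most $|\log\Theta'-\log\widetilde\Theta'|\le\kappa$, and this set has measure at most $s$.
\end{proof}

We also need the following estimate, which is proved in the appendix.

\begin{lemma}\label{lem-disorder}
Let $V=U+\sigma\xi$ on a finite interval, where $U$ and $\sigma$ are not random, $0\le\sigma\le1$, and the $\xi(n)$ are independent and uniform on $[0,1]$. Let $G(x,y;E)$ be the Green's function on the interval. There are absolute constants $C$ and $c$ such that for $x\le y$,
\[
 \E\int_J|G(x,y;E)|^{1/8}\,dE\le C\exp\Bigl(-c\sum_{n=x}^{y-2}\min\bigl(\sigma(n),\sigma(n+1)\bigr)^2\Bigr).
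\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop-pp}]
We consider only $k$ so large that $\omega\in L_k$. Let $\Lambda_k=\{n:|n|<p_k/2\}$; its elements are distinct modulo $p_k$. Let $\mu_k$ and $\mu'_k$ be the spectral measures of $\delta_0$ for the potentials $f_k(\omega+\cdot)$ and $f_{k+1}(\omega+\cdot)$ on $\Lambda_k$. Write $p=p_k$. We claim that
\begin{equation}\label{eq-claim}
 |\E\Psi_a(\mu_k)-\E\Psi_a(\mu_k')|\le C/p,\qquad |\E\Psi_a(\mu'_k)-\E\Psi_a(\mu_{k+1})|\le C/p,
\end{equation}
with $C$ independent of $a$ and $k$.

For the first inequality, condition on all the variables except $\xi_k(\omega)$. Within $\Lambda_k$ this variable affects only the site $0$. Apply Lemma~\ref{lem-rank-one} with $s=\varepsilon_k\ge1/p$. Let $Z$ be the $p^{-3}$-neighborhood of the eigenvalues of $H_+$ and $H_-$, so that $|Z|\le2p^{-2}$. The two potentials differ by at most $p^{-12}$. So outside $Z$ we have $\|u_\pm\|\le p^3$ and $\|u_\pm-\widetilde u_\pm\|\le2p^{-6}$, and we may take $\kappa=Cp^{-3}$. The first inequality follows.

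For the second, we apply Lemma~\ref{lem-rank-one} to the intervals $\Lambda_k$ and $\Lambda_{k+1}$, conditioning on all the variables except $\xi_{k+1}(\omega)$. Now $s=p^{-12}$, so it suffices to obtain $\kappa=Cp^{-13}$ with $\E|Z|\le Cp^{-13}$. We treat the positive half of the interval; the negative half is the same. If $N$ is the right endpoint of $\Lambda_k$, then
\[
 u_+-\widetilde u_+=u_+(N)\,w,\qquad\text{where }w=(\widetilde H_+-E)^{-1}\delta_{N+1}.
\]

The variables $\xi_k$ are independent on $\Lambda_k$, and $\sigma_k\ge1/R_k\ge p^{-1/4}$. Conditioning on the variables of the other levels, we get from Lemma~\ref{lem-disorder} that
\[
 \E\int_J|u_+(N)|^{1/8}\,dE\le C\exp(-cp^{1/2}).
\]
Similarly the variables $\xi_{k+1}$ are independent on $\Lambda_{k+1}$. With $R=R_{k+1}\ge p^{36}$, their coefficient is $p^{-12}$ on $[1,R]$ and at least $1/R$ everywhere. Use $\|w\|^{1/8}\le\sum_y|w(y)|^{1/8}$, and sum separately over $y\le N+1$, over $N+1<y\le R$, and over $y>R$. Lemma~\ref{lem-disorder} gives
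\[
 \E\int_J\|w\|^{1/8}\,dE\le C\bigl(p+p^{24}+R^2\exp(-cR^{1/3})\bigr)\le Cp^{24}.
\]

By Markov's inequality, outside a subset of $J$ of expected measure $Cp^{-13}$ we have $\|w\|\le p^{296}$ and $|u_+(N)|\le p^{-323}$. Removing the $p^{-14}$-neighborhood of the eigenvalues of $H_+$ as well, we also have $\|u_+\|\le p^{14}$. On the remaining set,
\[
 \|u_+-\widetilde u_+\|\le p^{-27}\qquad\text{and}\qquad\bigl|\|u_+\|^2-\|\widetilde u_+\|^2\bigr|\le3p^{-13}.
\]
This completes the proof of \eqref{eq-claim}.

The measures $\mu_k$ converge weakly to $\mu_{f,\omega}$. By semicontinuity, Fatou's lemma and \eqref{eq-claim},
\[
 \E\Psi_a(\mu_{f,\omega})\ge\E\Psi_a(\mu_k)-C\sum_{j\ge k}1/p_j .
\]
Each $\mu_k$ is pure point. Letting $a\to0$ and then $k\to\infty$, we find that the expected total mass of the atoms of $\mu_{f,\omega}$ is $1$.
\end{proof}

\section{The Continuum}\label{sec-cont}

The proof of Theorem~\ref{thm-cont} is short, since only singularity is asserted for the second potential. We need two facts about operators on $L^2(\R)$ with a continuous periodic potential $U$. First, the spectrum is purely absolutely continuous. Second, there are continuous functions $W$ of arbitrarily small norm for which $-d^2/dx^2+U+W$ has pure point spectrum. Indeed, by \cite{DSS02} this holds almost surely for a sum of translates of a fixed bump, one in each period, with bounded, nonconstant, independent and identically distributed coefficients.

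\begin{proof}[Proof of Theorem~\ref{thm-cont}]
Fix unit vectors $h_1,h_2,\dots$ with dense span in $L^2(\R^d)$, each a product of functions of one variable. For a $d$-tuple $U=(U_i)$ of continuous functions bounded by $1$, let $\mu_l(U)$ be the spectral measure of $h_l$ for $-\Delta+\sum_i U_i(x_i)$. It is a convolution of $d$ measures. By strong resolvent convergence, each factor is weakly continuous under locally uniform convergence of $U_i$.

We shall construct periodic tuples $U^k$, shifts $t^k\in\R^d$, and numbers $\delta_k>0$, beginning with $U^0=0$, $t^0=0$ and a small $\delta_1$. Write $\widetilde U_i^k=U_i^k(\cdot+t_i^k)$.

Given $U^{k-1}$, $t^{k-1}$ and $\delta_k$, choose continuous $W_i$ with $\|W_i\|_\infty\le\delta_k$ so that the operators with potentials $\widetilde U_i^{k-1}+W_i$ have pure point spectrum. By the semicontinuity of $S$, there are $R$ and $\delta_{k+1}\le\delta_k/2$ such that
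\begin{equation}\label{eq-open}
 S(\mu_l(U'))<1/k\qquad(l\le k)
\end{equation}
whenever $U'$ is within $2\delta_{k+1}$ of $\widetilde U^{k-1}+W$ on $[-R,R]$. Cut off each $W_i$ to have compact support, without changing it on $[-R,R]$. For a large multiple $\ell_i$ of the period of $U_i^{k-1}$, set
\[
 t_i^k=t_i^{k-1}+\ell_i,\qquad U_i^k=U_i^{k-1}+\sum_{j\in\Z}W_i(\cdot-t_i^k-2j\ell_i).
\]
Then $\widetilde U^k=\widetilde U^{k-1}+W$ on $[-R,R]$. Moreover $U^k-U^{k-1}$ and $\widetilde U^k-\widetilde U^{k-1}$ are bounded by $\delta_k$.

As $\ell_i\to\infty$, the function $U_i^k$ converges locally uniformly to $U_i^{k-1}$. Choose $\ell_1,\dots,\ell_d$ in turn. At each turn the other $d-1\ge1$ potentials are fixed and periodic, so their factors are absolutely continuous. By Lemma~\ref{lem-average} we can therefore arrange that
\[
 \|\mu_l(U^k)-\mu_l(U^{k-1})\|\le2^{-k}\qquad(l\le k).
\]

The sequences $U^k$ and $\widetilde U^k$ have uniform limits $U$ and $\widetilde U$, and $\widetilde U$ is the uniform limit of the translates of $U$ by $t^k$. Every $\mu_l(U)$ is absolutely continuous. Since $\widetilde U$ is within $2\delta_{k+1}$ of $\widetilde U^k$, it satisfies \eqref{eq-open} for all $k$, and so every $\mu_l(\widetilde U)$ is singular. Take $V=\sum_iU_i(x_i)$ and $\widetilde V=\sum_i\widetilde U_i(x_i)$.
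\end{proof}

\section*{Appendix: Review of a Localization Estimate}

Lemma~\ref{lem-disorder} is a fractional moment bound in the sense of \cite{AM93}. Its mechanism goes back to Kunz and Souillard \cite{KS80}; see \cite{SVW98} for the formulation in terms of unitary representations. We include a proof because we need the dependence on $\sigma$, and uniformity in $U$.

Let $\pi$ be the unitary representation of $SL(2,\R)$ on $L^2(\R^2)$ given by $\pi(g)F=F\circ g^{-1}$. Put
\[
 N(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \varrho=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \delta(F)=\|\pi(N(2))F-F\| .
\]
The sector $Y=\{|x_1|<|x_2|\}$ and its images under $N(2)$ and $N(-2)$ are pairwise disjoint, so $\|1_YF\|\le\|F\|/\sqrt3+\delta(F)$. The rotation $\varrho$ interchanges $Y$ and its complement, up to a null set. Hence
\[
 \delta(F)+\delta(\pi(\varrho)F)\ge\bigl(1/\sqrt2-1/\sqrt3\bigr)\|F\| .
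\]

For $0\le\sigma\le1$ let $K_\sigma=\int_0^1\pi(N(-\sigma t))\,dt$. The spectral theorem for the group $\pi(N(t))$, together with the inequality $1-(\sin x/x)^2\ge c\min(1,x^2)$, gives
\[
 \|F\|^2-\|K_\sigma F\|^2\ge c\sigma^2\delta(F)^2\ge c\sigma^2\delta(K_\sigma F)^2 .
\]
Apply this to $F$, and then with $\sigma'$ to $\pi(\varrho)K_\sigma F$, and add. By the previous inequality,
\[
 \|F\|^2-\|K_{\sigma'}\pi(\varrho)K_\sigma F\|^2\ge c\min(\sigma,\sigma')^2\|K_\sigma F\|^2 .
\]
It follows that $\|K_{\sigma'}\pi(\varrho)K_\sigma\|\le\exp(-c\min(\sigma,\sigma')^2)$.

The transfer matrix $T$ from $x$ to $y$ is the ordered product of the independent matrices $N(E-V(n))\varrho$ for $x\le n<y$. The expectation of $\pi$ on such a factor is $\pi(N(E-U(n)))K_{\sigma(n)}\pi(\varrho)$, in which the first two operators commute. Group the factors in adjacent pairs, in the better of the two possible ways. If $\Sigma$ denotes the sum in the statement of the lemma, we get $\|\E\pi(T)\|\le e^{-c\Sigma}$. The image of the unit disc under $T$ contains the disc of radius $1/\|T\|$. So testing on the indicator function of the unit disc gives
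\[
 \E\|T\|^{-2}\le e^{-c\Sigma}\qquad\text{for every real }E .
\]

It remains to pass to the Green's function. If $E$ is not an eigenvalue, let $\psi_-$ and $\psi_+$ be solutions satisfying the left and right boundary conditions, with Wronskian $1$. Put $\vec\psi_\pm(n)=(\psi_\pm(n),\psi_\pm(n-1))$, and for $n\le n'$ define
\[
 \Gamma(n,n')=|\vec\psi_-(n)|\,|\vec\psi_+(n')| .
\]
Since $|G(n,n')|=|\psi_-(n)\psi_+(n')|$, the quantity $\Gamma(n,n')$ is at least $|G(n,n')|$. It is also at most $1$ plus the sum of the absolute values of four entries of $G$. Each entry is the Borel transform of a signed measure of norm at most $1$. So Boole's weak type inequality gives $\int_J\Gamma(n,n')^{1/2}\,dE\le C$.

Expanding a vector in the basis $\vec\psi_\pm(x)$ shows that
\[
 \|T\|\le|\vec\psi_+(x)|\,|\vec\psi_-(y)|+|\vec\psi_-(x)|\,|\vec\psi_+(y)| .
\]
Multiplying by $\Gamma(x,y)$, we obtain
\[
 |G(x,y)|\le\Gamma(x,y)\le\bigl(\Gamma(x,x)\Gamma(y,y)+\Gamma(x,y)^2\bigr)\,\|T\|^{-1}.
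\]
The fourth root of the expression in parentheses has bounded integral over $J$. By the Cauchy--Schwarz and Jensen inequalities,
\[
 \E\int_J|G(x,y)|^{1/8}\,dE\le C\Bigl(\int_J\E\|T\|^{-1/4}\,dE\Bigr)^{1/2}\le Ce^{-c\Sigma/16},
\]
which proves the lemma. \qed

\begin{thebibliography}{AvMS90}

\bibitem[AM93]{AM93} M.~Aizenman and S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993), 245--278.

\bibitem[AvMS90]{AvMS90} J.~Avron, P.~van Mouche and B.~Simon, On the measure of the spectrum for the almost Mathieu operator, \emph{Comm. Math. Phys.} 132 (1990), 103--118.

\bibitem[BJ02]{BJ02} J.~Bourgain and S.~Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, \emph{J. Statist. Phys.} 108 (2002), 1203--1218.

\bibitem[BY26]{BY26} S.~Becker and M.~Yang, Lenses make many points: pure point spectrum disproves Simon's $L^2$ conjecture, arXiv:2610.31637.

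\bibitem[DG16]{DG16} D.~Damanik and A.~Gorodetski, An extension of the Kunz--Souillard approach to localization in one dimension and applications to almost-periodic Schr\"odinger operators, \emph{Adv. Math.} 297 (2016), 149--173.

\bibitem[DGS15]{DGS15} D.~Damanik, A.~Gorodetski and B.~Solomyak, Absolutely continuous convolutions of singular measures and an application to the square Fibonacci Hamiltonian, \emph{Duke Math. J.} 164 (2015), 1603--1640.

\bibitem[DSS02]{DSS02} D.~Damanik, R.~Sims and G.~Stolz, Localization for one-dimensional, continuum, Bernoulli--Anderson models, \emph{Duke Math. J.} 114 (2002), 59--100.

\bibitem[FHS06]{FHS06} R.~Froese, D.~Hasler and W.~Spitzer, Transfer matrices, hyperbolic geometry and absolutely continuous spectrum for some discrete Schr\"odinger operators on graphs, \emph{J. Funct. Anal.} 230 (2006), 184--221.

\bibitem[Fur97]{Fur97} A.~Furman, On the multiplicative ergodic theorem for uniquely ergodic systems, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 797--815.

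\bibitem[HT16]{HT} N.~Higson and Q.~Tan, On a spectral theorem of Weyl, arXiv:1611.03396.

\bibitem[Jit99]{Jit99} S.~Jitomirskaya, Metal-insulator transition for the almost Mathieu operator, \emph{Ann. of Math.} 150 (1999), 1159--1175.

\bibitem[JS94]{JS94} S.~Jitomirskaya and B.~Simon, Operators with singular continuous spectrum, III. Almost periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} 165 (1994), 201--205.

\bibitem[Kot97]{Kot97} S.~Kotani, Generalized Floquet theory for stationary Schr\"odinger operators in one dimension, \emph{Chaos Solitons Fractals} 8 (1997), 1817--1854.

\bibitem[KS80]{KS80} H.~Kunz and B.~Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} 78 (1980), 201--246.

\bibitem[LS99]{LS99} Y.~Last and B.~Simon, Eigenfunctions, transfer matrices, and absolutely continuous spectrum of one-dimensional Schr\"odinger operators, \emph{Invent. Math.} 135 (1999), 329--367.

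\bibitem[P\"os83]{Pos83} J.~P\"oschel, Examples of discrete Schr\"odinger operators with pure point spectrum, \emph{Comm. Math. Phys.} 88 (1983), 447--463.

\bibitem[Sim82]{Sim82} B.~Simon, Almost periodic Schr\"odinger operators: a review, \emph{Adv. in Appl. Math.} 3 (1982), 463--490.

\bibitem[Sim95]{Sim95} B.~Simon, Operators with singular continuous spectrum, I. General operators, \emph{Ann. of Math.} 141 (1995), 131--145.

\bibitem[Sim96]{Sim96} B.~Simon, Operators with singular continuous spectrum, VII. Examples with borderline time decay, \emph{Comm. Math. Phys.} 176 (1996), 713--722.

\bibitem[SVW98]{SVW98} C.~Shubin, R.~Vakilian and T.~Wolff, Some harmonic analysis questions suggested by Anderson--Bernoulli models, \emph{Geom. Funct. Anal.} 8 (1998), 932--964.

\bibitem[SW86]{SW86} B.~Simon and T.~Wolff, Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians, \emph{Comm. Pure Appl. Math.} 39 (1986), 75--90.

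\bibitem[Tes00]{Tes00} G.~Teschl, \emph{Jacobi Operators and Completely Integrable Nonlinear Lattices}, Math. Surveys Monogr. 72, Amer. Math. Soc., 2000.

\end{thebibliography}

\end{document}
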